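# Atoms and molecules have no bound states in a laser field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a system of charged particles with Coulomb interactions has no Floquet bound state in a nonzero monochromatic electric field that is not circularly polarized. The number of particles, the amplitude and the frequency are arbitrary, and threshold quasienergies are included. Finitely many further harmonics with the same polarization are allowed. Consequently every initial state ionizes completely.

## 1. The problem and the result

Consider $N\ge2$ particles in $\mathbb R^3$, with masses $M_j>0$ and charges $q_j\neq0$:

$$H_{\rm phys}(t)=\sum_j\Big(-\frac{\Delta_j}{2M_j}-q_jE(t)\cdot x_j\Big)+\sum_{j<k}\frac{q_jq_k}{|x_j-x_k|}.$$

The centre of mass is removed. We also allow $M_1=\infty$, with $x_1=0$. The basic example is hydrogen in an AC Stark field, $-\Delta-|x|^{-1}+E\cdot x\cos\omega t$.

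A *Floquet bound state* is an $L^2$ eigenvector of the propagator over one period. It is a long-standing problem whether such a state can exist, so that an atom would survive forever in a suitably tuned laser field. See the introductions of [7, 8].

### Best previous results

- **Weak fields.** Yajima [2], Graffi–Yajima [3] and Graffi–Grecchi–Silverstone [4] showed that a given bound state becomes a resonance in a sufficiently weak field. Decay follows if a golden-rule coefficient is nonzero.
- **General spectral theory.** Møller–Skibsted [5] proved, for $N$-body systems, absence of singular continuous spectrum and exponential decay of non-threshold eigenfunctions. Skibsted [6] recently obtained propagation results, for regular potentials, on the orthogonal complement of the bound states. These results do not exclude eigenvalues.
- **Arbitrary strength.** Costin, Costin, Lebowitz and Rokhlenko [1] proved complete ionization for a one-dimensional delta well of oscillating strength. Costin–Lebowitz–Stucchio [7] treated a one-dimensional delta well in a dipole field. Costin–Lebowitz–Tanveer [8] treated hydrogen, with the electric field replaced by a radial, compactly supported forcing.

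To my knowledge, the problem for the actual dipole field was open even for hydrogen.

### What is new

Dot products of complex vectors are bilinear throughout.

**Theorem 1.** *Let*
$$E(t)=\operatorname{Re}\Big(\mathbf e\sum_{k=1}^mE_ke^{-ik\omega t}\Big),\qquad \omega>0,\quad E_k\in\mathbb C,\quad E_m\ne0,\quad \mathbf e\in\mathbb C^3,\quad \mathbf e\cdot\mathbf e\neq0 .$$
*For every $N$ and all masses and charges as above:*

*(a) The propagator over one period has no eigenvalues. Its spectrum is purely absolutely continuous.*

*(b) Every $L^2$ solution $\psi(t)$ of the Schrödinger equation satisfies, for every $R$,*
$$\lim_{t\to+\infty}\|1_{|x|<R}\,\psi(t)\|=0 .$$

*(c) All particles separate in time mean: for all $j<k$ and all $R$,*
$$\lim_{S\to\infty}\frac1S\int_0^S\|1_{|x_j-x_k|<R}\,\psi(t)\|^2dt=0 .$$

The main assertion is the absence of eigenvalues. The condition $\mathbf e\cdot\mathbf e\ne0$ admits linear polarization and every elliptical polarization except the exactly circular one. Circular polarization and molecules with several clamped nuclei are not covered. No decay rate is claimed.

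### Method

We use the key idea of [1]. A Fredholm alternative reduces ionization to a homogeneous recurrence for the time harmonics. A solution at real quasienergy cannot radiate, so the recurrence is overdetermined, and the highest harmonic of the forcing makes the solution vanish.

In [1], absence of radiation means that the open channels vanish. Here it means that the eigenvector admits both outgoing and incoming complex dilations (§§3–4). The recurrence then makes the eigenvector entire in time, and the highest harmonic dominates at large imaginary time.

Complex dilation comes from [9] and, in the Floquet setting, from [2]. Dilation up to the angle $\pi/2$ was used in [10] to exclude positive eigenvalues. Complex time and the Phragmén–Lindelöf principle were used in [7], together with explicit solutions.

The new step (§5) ties the dilation parameter to the complex time, so that the field generates a real translation. The ordinary Phragmén–Lindelöf principle then just fails. The virial commutator supplies the missing margin.

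## 2. Setting

Let $X$ be a Euclidean space of dimension $d$, and let $p=-i\nabla$. A *system* on $X$ consists of the following data.

- Finitely many distinct orthogonal projections $\pi_\ell$ of rank 3, whose ranges span $X\neq0$, and real numbers $c_\ell\ne0$. Put $r_\ell=|\pi_\ell x|$ and $V=\sum_\ell c_\ell/r_\ell$.
- A real skew-symmetric map $J$ commuting with every $\pi_\ell$.
- A complex polynomial $A$ of degree $m\ge1$ with $A(0)=0$.
- A vector $v\in X$ such that
$$\pi_\ell v\neq0\quad\text{whenever }c_\ell<0. \tag{1}$$

Its Hamiltonian is
$$H(t)=p^2+V-\dot a(t)\cdot p,\qquad a(t)=2\operatorname{Re}\big(A(e^{-it})e^{iJ}v\big).$$

**Reduction to this form.** Use the metric $\sum 2M_j|x_j|^2$, omitting $j=1$ if $M_1=\infty$, and rescale so that $\omega=1$. Each $|x_j-x_k|$ is a constant multiple of some $r_\ell$.

After changing the $E_k$ we may assume $\mathbf e\cdot\mathbf e=1$. Then $\mathbf e=e_1\cosh b+ie_2\sinh b$ with $e_1,e_2$ real and orthonormal. Thus $\mathbf e=e^{iJ}e_1$, where $J$ is $b$ times the generator of rotations in their plane. Let $J$ act on all particles.

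The vector $v$ is a nonzero multiple of the projection of $(q_je_1/M_j)_j$ onto $X$. Condition (1) holds because opposite charges have different ratios $q_j/M_j$. For a suitable $A$ we get $H_{\rm phys}=p^2+V+\frac12\ddot a\cdot x$. The usual gauge transformation
$$\psi_{\rm phys}=\exp\Big(-\tfrac i2\dot a\cdot x-\tfrac i4\int_0^t\dot a^2\Big)\psi$$
leads to $H(t)$ and preserves all assertions of Theorem 1.

**The Floquet operator.** We use Hardy's inequality constantly:
$$\|u/|x|\,\|\le\|u/r_\ell\|\le2\|\nabla u\|. \tag{2}$$
In particular $1/r_\ell$ maps $H^1\to L^2$ and $L^2\to H^{-1}$. The operator $H(t)$ is self-adjoint on $H^2$ and has a unitary propagator $U(t,s)$.

Put $\mathbb T=\mathbb R/2\pi\mathbb Z$, $D_t=-i\partial_t$, and
$$\mathcal H^k=L^2(\mathbb T;H^k(X)),\qquad \mathcal H=\mathcal H^0,\qquad \mathcal W=\{u\in\mathcal H^1:\partial_tu\in\mathcal H^{-1}\}.$$
Unmarked norms are $L^2$ norms. Inner products are antilinear in the first entry.

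We recall the standard Floquet formalism [11]. The operator $K=D_t+H(t)$ is essentially self-adjoint on $C_c^\infty(\mathbb T\times X)$, and
$$(e^{-i\sigma K}u)(t)=U(t,t-\sigma)u(t-\sigma). \tag{3}$$
Moreover $e^{-2\pi iK}$ is unitarily equivalent to $1\otimes U(2\pi,0)$. Conjugation by $e^{it}$ shifts $K$ by 1.

**Deformations.** The operators $G=x\cdot\nabla+d/2$ and $\Lambda=(Jx)\cdot\nabla$ generate commuting unitary groups of dilations and rotations. For real $\theta,\tau$, conjugating $K$ by $e^{\theta G+\tau\Lambda}$ gives
$$K_{\theta,\tau}=D_t+e^{-2\theta}p^2+e^{-\theta}\big(V-(e^{-\tau J}\dot a)\cdot p\big).$$
For complex $\theta,\tau$ this formula defines an entire family of bounded maps $\mathcal W\to\mathcal H^{-1}$. For $0<|\beta|<\pi/2$ and $\alpha\in\mathbb R$, write
$$L=K_{i\beta,i\alpha}=D_t+e^{-2i\beta}p^2+e^{-i\beta}V-\dot\gamma(t)\cdot p,\qquad T=e^{i\beta G+i\alpha\Lambda}.$$
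Here $\gamma=e^{-i\beta}e^{-i\alpha J}a$ has mean zero, and $T$ is positive and self-adjoint. The formal adjoint of $L$ is $L^\dagger=K_{-i\beta,-i\alpha}$.

Call $\zeta$ *admissible* if $\beta\operatorname{Im}\zeta\ge0$ and $\zeta\notin\mathbb Z\setminus\{0\}$. Let $u^0$ be the time mean of $u$, and put $u^\perp=u-u^0$.

For $\zeta\ne0$ put $\mathcal X_\zeta=\mathcal H^1$. For the threshold $\zeta=0$, let $\mathcal X_0$ be the completion of $C_c^\infty(\mathbb T\times X)$ in the norm
$$\|u\|_{\mathcal X_0}^2=\|\nabla u\|^2+\|u^\perp\|^2 .$$
By (2), this is a space of locally square integrable functions. In all cases $\mathcal X_\zeta^*\subset\mathcal H^{-1}$ and $\|g\|_{\mathcal X_\zeta^*}\le C\|\langle x\rangle g\|$. The operator $L$ acts on $\mathcal X_\zeta$ in the sense of distributions.

**Proposition 2.** *For every system:*

*(i) $K$ has no eigenvalues.*

*(ii) $L-\zeta$ is injective on $\mathcal X_\zeta$, for all $\beta,\alpha$ as above and all admissible $\zeta$.*

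A *cluster space* is a nonzero sum $Y$ of some of the spaces $\operatorname{Ran}\pi_\ell$. Write $x_Y$ for the orthogonal projection of $x$ onto $Y$. The terms with $\operatorname{Ran}\pi_\ell\subset Y$, together with $J|_Y$, $A$ and $v_Y$, form a system on $Y$. Denote its operators by $K_Y$ and $L_Y$. Let $I_Y$ be the sum of the remaining terms of $V$.

We prove Proposition 2 by induction on $d$. **In §§3–5 we assume it for all cluster spaces $Y\ne X$.** For $d=3$ this assumption is empty.

## 3. Compactness and the threshold

**Lemma 3.** *Let $\zeta$ be admissible, and let $\zeta_n=\zeta+i\epsilon_n\operatorname{sgn}\beta$ with $0\le\epsilon_n\to0$. If $u_n\rightharpoonup0$ in $\mathcal X_\zeta$ and $f_n=(L-\zeta_n)u_n\to0$ in $\mathcal X_\zeta^*$, then $u_n\to0$ in $\mathcal X_\zeta$.*

*Proof.* **Step 1. For every cluster space $Y$ and every $\chi\in C_c^\infty(Y)$, we have $\chi(x_Y)u_n\to0$ in $\mathcal H$.**

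Write $x=(y,z)\in Y\oplus Y^\perp$. By (2) and the equation, $\chi u_n$ is bounded in $\mathcal W$, hence in $L^2(Y^\perp;H^{1/2}(\mathbb T\times Y))$. Expand it in a Fourier series in $(t,y)$, on $\mathbb T$ times a cube. The tails are small uniformly in $n$. So it suffices to show that, for each $g\in C_c^\infty(\mathbb T\times Y)$,
$$\langle g,u_n(\cdot,\cdot,z)\rangle\to0\quad\text{in }L^2(Y^\perp). \tag{4}$$
For $Y=X$ this is weak convergence. Let $Y\neq X$, and assume by downward induction that Step 1 holds for all larger cluster spaces.

First, $\chi I_Yu_n\to0$ in $\mathcal H^{-1}$. Indeed, consider a term $c_\ell/r_\ell$ of $I_Y$. On $\operatorname{supp}\chi\cap\{r_\ell<R\}$, the projection of $x$ onto the larger cluster space $Y+\operatorname{Ran}\pi_\ell$ is bounded, so $u_n\to0$ there in $L^2$. The region $r_\ell\geq R$ contributes $O(1/R)$ in $\mathcal H$, uniformly in $n$.

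Take the Fourier transform in $z$, and put
$$L(\xi)=L_Y-\zeta+e^{-2i\beta}\xi^2-\dot\gamma\cdot\xi .$$
The equation now gives, for each $h\in C_c^\infty(\mathbb T\times Y)$,
$$\langle L(\xi)^\dagger h,\hat u_n(\xi)\rangle\to0\quad\text{in }L^2_{\rm loc}(Y^\perp). \tag{5}$$
Define $\|\phi\|_\xi^2=\|\phi\|^2_{\mathcal X_\zeta(Y)}+\xi^2\|\phi\|^2$. Then $\int\|\hat u_n(\xi)\|_\xi^2\,d\xi\le C$.

Each $L(\xi_0)$ is injective on the Hilbert space with norm $\|\cdot\|_{\xi_0}$. For $\xi_0=0$ this is Proposition 2(ii) for $Y$. For $\xi_0\neq0$ the space is $\mathcal H^1(Y)$. Conjugation by $e^{i\gamma\cdot\xi_0}$ then turns $L(\xi_0)$ into $L_Y-\zeta'$, where $\zeta'=\zeta-e^{-2i\beta}\xi_0^2$ satisfies $\beta\operatorname{Im}\zeta'>0$. So Proposition 2(ii) applies again.

It follows that the functionals $L(\xi_0)^\dagger h$ are dense in the dual space. Given $\delta>0$, choose $h$ that approximates $g$ in this way to within $\delta$. For $\xi$ near $\xi_0$ we obtain
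$$|\langle g,\phi\rangle|\le|\langle L(\xi)^\dagger h,\phi\rangle|+3\delta\|\phi\|_\xi .$$
Cover $|\xi|\le1/\delta$ by finitely many such neighbourhoods and make them disjoint. For $|\xi|>1/\delta$ use $|\langle g,\phi\rangle|\le\delta\|g\|\|\phi\|_\xi$. By (5), the upper limit of the norm in (4) is $O(\delta)$. This proves (4).

**Step 2. Nonzero momenta.** Let $V^R$ be obtained from $V$ by smoothly cutting off each term to $r_\ell\geq R$, on the scale $R$. By Step 1, $(V-V^R)u_n\to0$ in $\mathcal H^{-1}$. Also
$$|V^R|\le C/R,\qquad \|\nabla(V^Ru_n)\|\le CR^{-1}\|\nabla u_n\|.$$
Hence $Vu_n\to0$ in $\mathcal H^{-1}$ if $\zeta\neq0$. If $\zeta=0$, then $1_{|p|\ge\delta}Vu_n\to0$ in $\mathcal H^{-1}$ for every $\delta>0$.

For $\xi\in X$, consider on $L^2(\mathbb T)$ the operator
$$D_t+e^{-2i\beta}\xi^2-\dot\gamma\cdot\xi-\zeta_n .$$
Its inverse has norm at most $C\langle\xi\rangle^{-2}$. This holds for all $\xi$ if $\zeta\neq0$, and for $|\xi|\geq\delta$ if $\zeta=0$. For large $\xi$, take the imaginary part of the quadratic form. For bounded $\xi$, conjugate by $e^{i\gamma\cdot\xi}$ and note that $\zeta_n-e^{-2i\beta}\xi^2$ stays away from $\mathbb Z$.

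This proves the lemma for $\zeta\ne0$. For $\zeta=0$ it gives
$$1_{|p|\ge\delta}\,u_n\to0\quad\text{in }\mathcal H^1,\quad\text{for every }\delta>0. \tag{6}$$

**Step 3. The threshold $\zeta=0$.** Since $u_n^\perp$ is bounded in $\mathcal H$, (6) gives $\nabla u_n^\perp\to0$ in $\mathcal H$. By (2), also $Vu_n^\perp\to0$. The function $y_n=u_n^\perp-\gamma\cdot\nabla u_n^0$ has mean zero, and
$$D_ty_n=f_n^\perp+(\zeta_n-e^{-2i\beta}p^2-e^{-i\beta}V)u_n^\perp+(\dot\gamma\cdot p\,u_n^\perp)^\perp\to0\quad\text{in }\mathcal H^{-1}.$$
Thus $y_n\to0$ in $\mathcal H^{-1}$, and by (6) also in $\mathcal H$.

The operator $(\dot\gamma\cdot\nabla)(\gamma\cdot\nabla)$ is a time derivative and has mean zero. The time mean of the equation is therefore
$$(e^{-i\beta}p^2+V-e^{i\beta}\zeta_n)u_n^0=e^{i\beta}\big(f_n+\dot\gamma\cdot p\,y_n\big)^0 .$$
The right side tends to zero in $\mathcal X_0^*$. Pair the equation with $\chi(x/R)^2u_n^0$, where $\chi\in C_c^\infty$ is real and equals 1 near 0, and take imaginary parts. The real potential drops out. The kinetic term and the $\zeta_n$ term have the same sign. The cutoff error vanishes as $R\to\infty$, by (2). We obtain
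$$|\sin\beta|\,\|\nabla u_n^0\|^2\le o(1)\|\nabla u_n^0\|.$$
So $\nabla u_n^0\to0$, and then $u_n^\perp=y_n+\gamma\cdot\nabla u_n^0\to0$. ∎

**Lemma 4.** *If $\lambda$ is real and admissible, $u\in\mathcal X_\lambda$ and $(L-\lambda)u=0$, then $u\in\mathcal W\cap\mathcal X_\lambda^*$.*

*Proof.* For $\lambda\neq0$ this follows from the equation. For $\lambda=0$ it suffices to prove $\langle x\rangle u\in\mathcal H$.

By Lemma 3 there are $R_0$ and $C$ such that
$$\|\phi\|_{\mathcal X_0}\le C\|L\phi\|_{\mathcal X_0^*}\quad\text{if }\phi\in\mathcal X_0\text{ vanishes for }|x|<R_0. \tag{7}$$
Otherwise a normalized sequence escaping to infinity would contradict that lemma.

Take a smooth $\chi$ with $\chi=0$ for $|x|\le1$ and $\chi=1$ for $|x|\ge2$. Put $\chi_R=\chi(\cdot/R)$ and $\nu(R)=\|\chi_Ru\|_{\mathcal X_0}$. Let $\|\cdot\|_R$ be the $L^2$ norm over $R<|x|<2R$. By (2),
$$\|\nabla u\|_R+\|u^\perp\|_R+R^{-1}\|u\|_R\le C\nu(R/2). \tag{8}$$
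With $k=\gamma\cdot\nabla\chi_R$ we have
$$L(\chi_Ru)=e^{-2i\beta}\big(u\Delta\chi_R-2\nabla\cdot(u\nabla\chi_R)\big)+i\dot k\,u .$$
Pair this with a test function $h=h^0+h^\perp$. Every contribution except $\langle h^0,\dot ku\rangle$ is bounded directly by $CR^{-1}\|u\|_R\|h\|_{\mathcal X_0}$. For that one, integrate by parts in $t$ and use $Lu=0$ and (2):
$$|\langle h^0,\dot ku\rangle|=|\langle\bar kh^0,\partial_tu\rangle|\le C(\|u\|_R+\|\nabla u\|_R)\,\|\nabla(\bar kh^0)\|.$$
Here $\|\nabla(\bar kh^0)\|\le CR^{-1}\|\nabla h\|$. So (7) and (8) give, for large $R$,
$$\nu(R)\le CR^{-1}\|u^0\|_R+CR^{-1}\nu(R/2). \tag{9}$$

We may assume that $\nu$ never vanishes, since otherwise $u$ has compact support. We claim that $R^{-1}\|u^0\|_R=o(\nu(R/2))$.

By (8), the functions $\phi_R(x)=R^{d/2-1}u^0(Rx)/\nu(R/2)$ are bounded in $H^1(\Omega)$, where $\Omega=\{1<|x|<2\}$. The time mean of $Lu=0$ has the form $Vu^0=\nabla\cdot Z$ with $\|Z\|_R\le C\nu(R/2)$. Since $V$ is homogeneous of degree $-1$, it follows that
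$$V\phi_R=O(1/R)\quad\text{in }H^{-1}(\Omega).$$
Every $L^2(\Omega)$ limit point $\phi$ therefore satisfies $V\phi=0$.

The function $V$ is real analytic on the connected set where all $r_\ell>0$. It is not identically zero, because the $\pi_\ell$ are distinct. So $V\neq0$ almost everywhere, and $\phi=0$. Rellich's theorem now proves the claim.

By (9), $\nu(R)=o(\nu(R/2))$. Thus $\nu(2^j)$ decays faster than every power of $2^{-j}$, and (8) gives $\langle x\rangle u\in\mathcal H$. ∎

## 4. Bound states are both outgoing and incoming

Let $\mathcal D$ be the span of the Schwartz functions
$$e^{int}Q(x)|x|^ce^{-\log^2|x|},\qquad n\in\mathbb Z,\quad c\in\mathbb C,\quad Q\text{ a polynomial}.$$
Spherical harmonics and the Fourier transform in $\log|x|$ show that $\mathcal D$ is dense in $\mathcal H$. Since $|x|\mathcal D=\mathcal D$, it also separates the points of $\mathcal X_0$.

The elements of $\mathcal D$ are entire vectors for $e^{\theta G+\tau\Lambda}$, and $\mathcal D$ is invariant under these maps for all complex $\theta,\tau$. Being a dense subspace of $D(T)$ invariant under the unitary group $T^{is}$, it is a core for $T$.

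**Lemma 5.** *If $\beta\operatorname{Im}\zeta>0$, then $L-\zeta:\mathcal W\to\mathcal H^{-1}$ is invertible, and*
$$\langle T^{-1}h,(L-\zeta)^{-1}Tg\rangle=\langle h,(K-\zeta)^{-1}g\rangle\qquad(g,h\in\mathcal D). \tag{10}$$
*For $\zeta\in\mathbb R\setminus\mathbb Z$, the map $L-\zeta$ is Fredholm of index zero.*

*Proof.* Take $\beta>0$. The other sign is symmetric. For $(\theta,\tau)$ in a compact subset of $\{0<\operatorname{Im}\theta<\pi/2\}\times\mathbb C$, and $\operatorname{Im}\zeta$ large,
$$-\operatorname{Im}\langle u,(K_{\theta,\tau}-\zeta)u\rangle\ge c\|u\|^2_{\mathcal H^1}.$$
The equation controls $\partial_tu$ as well. The method of continuity, starting from $D_t+e^{-2\theta}p^2-\zeta$, shows that $K_{\theta,\tau}-\zeta$ is invertible.

For $(\theta,\tau)=(ib,0)$ with $0<b\le\beta$, the left side is at least
$$\sin2b\,\|\nabla u\|^2-C\sin b\,\|u\|\|\nabla u\|+\operatorname{Im}\zeta\,\|u\|^2 .$$
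So one lower bound on $\operatorname{Im}\zeta$ works for all these $b$, and the inverses are uniformly bounded on $\mathcal H$.

The function
$$\langle e^{\bar\theta G+\bar\tau\Lambda}h,(K_{\theta,\tau}-\zeta)^{-1}e^{\theta G+\tau\Lambda}g\rangle$$
is holomorphic and invariant under real translations of $(\theta,\tau)$. Hence it is locally constant. Move from $(i\beta,i\alpha)$ to $(i\beta,0)$, and then to $(ib,0)$ with $b\downarrow0$. Every weak limit point of $(K_{ib,0}-\zeta)^{-1}e^{ibG}g$ solves $(K-\zeta)u=g$ in distributions. By essential self-adjointness it equals $(K-\zeta)^{-1}g$. This proves (10) for large $\operatorname{Im}\zeta$.

Now let $\zeta\ne0$ be admissible. By Lemma 3 and the equation, there is no normalized, weakly null sequence in $\mathcal W$ on which $L-\zeta$ tends to zero. So $L-\zeta$ has finite-dimensional kernel and closed range. Its index is locally constant, hence zero.

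By the analytic Fredholm theorem, $(L-\zeta)^{-1}$ is meromorphic in the upper half-plane, and (10) persists there. The right side of (10) has no poles. Since $\mathcal D$ is dense, neither does $(L-\zeta)^{-1}$. ∎

**Lemma 6.** *Let $\lambda$ be real and admissible, and let $P$ be the orthogonal projection onto $\ker(K-\lambda)$.*

*(i) For $g\in\mathcal D$ we have $Pg\in D(T)$, $TPg\in\mathcal W$ and $(L-\lambda)TPg=0$.*

*(ii) If $P=0$, then $L^\dagger-\lambda$ is injective on $\mathcal X_\lambda$.*

*Proof.* Let $\zeta_n=\lambda+in^{-1}\operatorname{sgn}\beta$ and $u_n=(\lambda-\zeta_n)(L-\zeta_n)^{-1}Tg$. Then $(L-\zeta_n)u_n\to0$ in $\mathcal X_\lambda^*$. By (10) and the spectral theorem,
$$\langle h,u_n\rangle\to\langle Th,Pg\rangle\qquad(h\in\mathcal D). \tag{11}$$
The sequence $u_n$ is bounded in $\mathcal X_\lambda$. Otherwise a normalized subsequence would be weakly null by (11), contradicting Lemma 3.

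Hence $u_n\rightharpoonup u$ with $(L-\lambda)u=0$. By Lemma 4, $u\in\mathcal W$. Since $\mathcal D$ is a core, (11) gives $Pg\in D(T)$ and $TPg=u$. This proves (i).

Suppose $P=0$, so that $u_n\rightharpoonup0$. Let $y\in\mathcal X_\lambda$ solve $(L^\dagger-\lambda)y=0$. Lemma 4, applied to $L^\dagger$, gives $y\in\mathcal W\cap\mathcal X_\lambda^*$. Therefore
$$\langle y,Tg\rangle=(\lambda-\zeta_n)^{-1}\langle y,(L-\zeta_n)u_n\rangle=\langle y,u_n\rangle\to0 .$$
Thus $y\perp\mathcal D$, and $y=0$. ∎

Both signs of $\beta$ and $\alpha$ are allowed in these lemmas. So Proposition 2(ii) follows from Proposition 2(i), which we now prove.

## 5. Complex time

Suppose $K$ has an eigenvalue $\lambda$. We may take $\lambda\in[0,1)$. Choose $g\in\mathcal D$ with $Pg\ne0$.

### 5.1 Continuation in time

Apply Lemma 6(i) with $\alpha=1$ and both signs of $\beta$. By the joint spectral theorem for $G$ and $\Lambda$, the function
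$$e^{\theta G+i\Lambda}Pg=\sum_{n\in\mathbb Z}\phi_n(\theta)e^{-int}$$
is nonzero and holomorphic for $|\operatorname{Im}\theta|<\pi/2$, with values in $\mathcal H$. It is bounded on closed substrips.

Put $w=-it$. In this variable $e^{-iJ}a(t)$ becomes
$$\mathsf a(w)=A(e^w)v+\bar A(e^{-w})e^{-2iJ}v=\sum_{|k|\le m}a_ke^{kw},$$
where $\bar A$ has the conjugate coefficients. For $\theta=\pm i\beta$ with $0<\beta<\pi/2$, Lemma 6 gives the recurrence
$$(e^{-2\theta}p^2-\lambda-n)\phi_n=-e^{-\theta}\Big(V\phi_n+\sum_{|k|\le m}k\,a_k\cdot\nabla\phi_{n-k}\Big), \tag{12}$$
and the $\phi_n$ are bounded in $H^1$. Since $|e^{\mp2i\beta}\xi^2-\lambda-n|\ge c_\beta(\xi^2+|\lambda+n|)$, we get for large $|n|$
$$\|\phi_n\|_{H^2}+|n|^{1/2}\|\phi_n\|_{H^1}\le C_\beta\max_{|k|\le m}\|\phi_{n-k}\|_{H^1}.$$
Iterating this inequality for $\sup_{|n|\geq jm}\|\phi_n\|_{H^1}$ yields
$$\|\phi_n(\pm i\beta)\|_{H^2}\le C_\beta^{\,j+1}/\sqrt{j!},\qquad j=\lfloor|n|/m\rfloor. \tag{13}$$

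Apply the three-lines theorem to $\langle h,\phi_n(\theta)\rangle$ and $e^{-2\theta}\langle p^2h,\phi_n(\theta)\rangle$, for Schwartz functions $h$. It extends the bound (13) to $\|\phi_n(\theta)\|$ and $\|e^{-2\theta}p^2\phi_n(\theta)\|$ throughout $|\operatorname{Im}\theta|\le\beta$. So each $\phi_n$ is holomorphic with values in $H^2$, and (12) holds on the whole strip.

Consequently
$$\psi(\theta,w)=\sum_ne^{(\lambda+n)w}\phi_n(\theta)$$
is $H^2$-valued and holomorphic for $|\operatorname{Im}\theta|<\pi/2$ and $w\in\mathbb C$. For real $r$ it satisfies $\psi(\theta+r,w)=e^{rG}\psi(\theta,w)$, so its values lie in $D(G)$. Moreover
$$\partial_w\psi=\big(e^{-2\theta}p^2+e^{-\theta}V+e^{-\theta}\mathsf a'(w)\cdot\nabla\big)\psi . \tag{14}$$
Using $\sum_j x^j/\sqrt{j!}\le\sqrt2\,e^{x^2}$, we also obtain
$$\|\psi(\theta,w)\|\le\exp\big(C_\beta e^{2m|\operatorname{Re}w|}\big)\qquad(|\operatorname{Im}\theta|\le\beta). \tag{15}$$

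### 5.2 Tying the dilation to the time

Write $s=\sigma+i\varphi$. Near infinity, $A$ is the $m$-th power of a conformal map. So on a half-plane $\sigma\ge\sigma_0$ there is a holomorphic function $w(s)$ with
$$A(e^{w(s)})=e^s,\qquad w(s)=s/m+O(1),\qquad w'(s)=1/m+O(e^{-\sigma/m}).$$
We increase $\sigma_0>0$ when necessary. For $|\varphi|<\pi/2$ define
$$\Psi(s)=\psi(s,w(s)),\qquad u(s)=e^{-\sigma G}\Psi(s)=\psi(i\varphi,w(s)),\qquad F=\log\|\Psi\|=\log\|u\|.$$
The function $\Psi$ is holomorphic, so $F$ is subharmonic. By (15),
$$F\le C_\beta e^{2\sigma}\qquad(|\varphi|\le\beta<\pi/2). \tag{16}$$
By (14), $\partial_\sigma u=Bu$ and $\Psi'=e^{\sigma G}(B+G)u$, where
$$B=\eta p^2+e^{-i\varphi}w'V+e^\sigma v\cdot\nabla+\rho\cdot\nabla,\qquad \eta=e^{-2i\varphi}w',\qquad |\rho(s)|\le Ce^{-\sigma/m}. \tag{17}$$
The large term $e^\sigma v\cdot\nabla$ is now skew-adjoint. Put $\eta_1=\operatorname{Re}\eta$ and $q=\|\nabla u\|/\|u\|$. Where $u\ne0$, inequality (2) gives
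$$F_\sigma\le\eta_1q^2+C(\cos\varphi+e^{-\sigma/m})\,q. \tag{18}$$

Since $4/5>\pi/4$, we have $\eta_1\le-c<0$ for $4/5\le|\varphi|<\pi/2$. Maximizing (18) over $q$ and integrating in $\sigma$ gives
$$F\le C_1\sigma\cos^2\varphi+C_\beta\qquad(4/5\le|\varphi|\le\beta), \tag{19}$$
with $C_1$ independent of $\beta$.

With the growth (16), the strip $|\varphi|\le4/5$ is too wide for the ordinary Phragmén–Lindelöf principle. The next lemma overcomes this.

**Lemma 7.** *If $\sigma_0$ is large, then at all points with $|\varphi|\le7/10$ and $u\neq0$,*
$$F_{\sigma\sigma}+F_{\varphi\varphi}\ge3F_\sigma-C_2 .$$

*Proof.* We first show that for each $\delta>0$, uniformly in $\kappa\in\mathbb R$,
$$\|Vh\|\le\delta\big(\|(p^2-\kappa)h\|+\|\nabla h\|\big)+C_\delta\|h\|\qquad(h\in H^2). \tag{20}$$
In $\mathbb R^3$ we have
$$\int\frac{d\xi}{(\xi^2-\kappa)^2+\xi^2}=4\pi\int_0^\infty\frac{dk}{(k-\kappa/k)^2+1}\le4\pi^2,$$
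because $|k-\kappa/k|\ge|k-\sqrt{\max(\kappa,0)}|$. By Cauchy–Schwarz, $\|h\|_\infty\le C(\|(p^2-\kappa)h\|+\|\nabla h\|)$. Combine this with $\|h/|x|\|^2\le4\pi r\|h\|_\infty^2+r^{-2}\|h\|^2$ for small $r$. For a term $1/r_\ell$ on $X$, take the Fourier transform along $\ker\pi_\ell$, which only shifts $\kappa$. This proves (20).

Fix a point $s$, and scale so that $\|u\|=1$ there. Since $7/10<\pi/4$, we have $\eta_1\ge c>0$. Put $\mu=\langle u,(B+G)u\rangle$. Since $\Psi$ is holomorphic,
$$F_{\sigma\sigma}+F_{\varphi\varphi}=2\big(\|\Psi'\|^2-|\langle\Psi,\Psi'\rangle|^2\big)=2\|(B+G-\mu)u\|^2. \tag{21}$$
Differentiating $\langle p^2u,e^{rG}u\rangle=e^{2r}\langle e^{-rG}u,p^2u\rangle$ at $r=0$ gives the virial identity
$$\operatorname{Re}\langle p^2u,Gu\rangle=q^2 .$$

Let $\kappa=\operatorname{Re}\mu/\eta_1$ and $Z=\|(\eta p^2+e^\sigma v\cdot\nabla+G-\mu)u\|$. The operator in $Z$ is the sum of $\eta_1(p^2-\kappa)$ and a skew-symmetric part. That part consists of $G$ and a Fourier multiplier with imaginary symbol. Only $G$ contributes to the cross term, so
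$$Z^2\ge\eta_1^2\|(p^2-\kappa)u\|^2+2\eta_1q^2 .$$
By (20), if $\sigma_0$ is large, the remaining terms of $B$ satisfy
$$\|e^{-i\varphi}w'Vu+\rho\cdot\nabla u\|\le Z/20+C .$$
Hence (21) is at least $\frac74Z^2-C\ge\frac72\eta_1q^2-C$. By (18), this is at least $3F_\sigma-C_2$. ∎

**Lemma 8.** *On the line $\varphi=0$, we have $\|u(\sigma)\|\le C_\epsilon e^{\epsilon\sigma}$ for every $\epsilon>0$.*

*Proof.* Take $C_3\ge\max(C_1,C_2/3)$ and $\delta>0$. On the half-strip $\sigma\geq\sigma_0$, $|\varphi|\le4/5$, consider
$$F-C_3\sigma-b,\qquad b=\delta e^{5\sigma/2}\big(\tfrac45-\varphi^2\big)\geq\tfrac4{25}\delta e^{5\sigma/2}.$$
This function is upper semicontinuous. By (16), it tends to $-\infty$ as $\sigma\to\infty$. At a finite interior maximum we would have
$$F_\sigma=C_3+\tfrac52b,\qquad F_{\sigma\sigma}+F_{\varphi\varphi}\le\tfrac{25}4b-2\delta e^{5\sigma/2}.$$

If $|\varphi|\ge7/10$, the last expression is negative, because $\frac{25}4\cdot\frac{31}{100}<2$. This contradicts subharmonicity.

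If $|\varphi|\le7/10$, Lemma 7 gives $F_{\sigma\sigma}+F_{\varphi\varphi}\ge\frac{15}2b$. This is again a contradiction.

So the maximum lies on the boundary, where (16) and (19) bound it independently of $\delta$. Letting $\delta\to0$ gives $F\le C_3\sigma+C$ for $|\varphi|\le4/5$. By (19), a linear upper bound then holds on each strip $|\varphi|\le\beta$ with $4/5\le\beta<\pi/2$.

On this strip, apply the ordinary maximum principle to $F-C_1\sigma\cos^2\beta-\delta e^\sigma\cos\varphi$, and let $\delta\to0$. We get $F(\sigma)\le C_1\sigma\cos^2\beta+C_\beta$. Now take $\beta$ close to $\pi/2$. ∎

### 5.3 The contradiction

Set $\varphi=0$ and pass to the moving (Kramers–Henneberger) frame, $y(\sigma,x)=u(\sigma,x-e^\sigma v)$. By (17),
$$\partial_\sigma y=\big(w'H_++w'W(\sigma)+\rho\cdot\nabla\big)y,$$
where
$$H_+=p^2+\sum_{\pi_\ell v=0}\frac{c_\ell}{r_\ell},\qquad W(\sigma)=\sum_{\pi_\ell v\neq0}\frac{c_\ell}{|\pi_\ell(x-e^\sigma v)|}.$$
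By (1), $H_+\ge p^2$. In particular $H_+$ has no kernel. All attractive terms are in $W$, and they move at exponentially large speed.

Let $h$ be a unit vector whose spectral support for $H_+$ is a compact subset of $(0,\infty)$. Such vectors are dense in the unit sphere. Fix $\sigma$, and for $\tau\ge0$ put
$$h_\tau=\exp\big(-\overline{(w(\sigma+\tau)-w(\sigma))}\,H_+\big)h .$$
We may assume $\operatorname{Re}w'\geq1/(2m)$. The spectral theorem gives, with constants independent of $h$ and $\sigma$,
$$\|\nabla h_\tau\|\le C\tau^{-1/2},\qquad\|\partial_\tau h_\tau\|\le C\tau^{-1},\qquad\|\nabla\partial_\tau h_\tau\|\le C\tau^{-3/2}. \tag{22}$$
For each fixed $h$, the vector $h_\tau$ decays exponentially. By Lemma 8, $\langle h_\tau,y(\sigma+\tau)\rangle\to0$. The $H_+$ terms cancel in the $\tau$-derivative of this pairing. Therefore
$$|\langle h,y(\sigma)\rangle|\le C\int_0^\infty\Big(\|W(\sigma+\tau)h_\tau\|+e^{-(\sigma+\tau)/m}\tau^{-1/2}\Big)\|y(\sigma+\tau)\|\,d\tau. \tag{23}$$

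If $\pi_\ell v\neq0$, then
$$\int_{\mathbb R}\frac{dr}{|\pi_\ell(x-rv)|^2}=\frac{\pi}{|\pi_\ell v|\operatorname{dist}(\pi_\ell x,\mathbb R\pi_\ell v)}.$$
In two dimensions, $\int|f|^2/|z|\,dz\le2\|f\|\|\nabla f\|$, because $\nabla\cdot(z/|z|)=1/|z|$. Substituting $r=e^{\sigma+\tau}$, we get for every fixed $f\in H^1(X)$
$$\int_0^\infty e^{\sigma+\tau}\|W(\sigma+\tau)f\|^2d\tau\le C\|f\|\|\nabla f\|.$$
Put $\epsilon=1/(4m)$. By Cauchy–Schwarz,
$$\int_0^re^{\epsilon\tau}\|W(\sigma+\tau)f\|\,d\tau\le Ce^{-\sigma/2}\min(1,r)^{1/2}\big(\|f\|\|\nabla f\|\big)^{1/2}.$$
Write $h_\tau=-\int_\tau^\infty\partial_rh_r\,dr$ and apply the last bound to $f=\partial_rh_r$. With (22) this gives
$$\int_0^\infty e^{\epsilon\tau}\|W(\sigma+\tau)h_\tau\|\,d\tau\le Ce^{-\sigma/2}\int_0^\infty\min(1,r)^{1/2}r^{-5/4}dr\le Ce^{-\sigma/2}.$$

The quantity $\nu(\sigma_1)=\sup_{\sigma\ge\sigma_1}e^{-\epsilon\sigma}\|y(\sigma)\|$ is finite by Lemma 8. Taking the supremum over $h$ in (23), we find
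$$\nu(\sigma_1)\le Ce^{-\sigma_1/(2m)}\,\nu(\sigma_1).$$
So $y(\sigma)=0$ for all large $\sigma$.

The entire function $w\mapsto\psi(0,w)$ thus vanishes on a curve, hence identically. All $\phi_n(0)$ vanish, so $e^{i\Lambda}Pg=0$ and $Pg=0$. This contradiction completes the induction and proves Proposition 2. ∎

## 6. Proof of Theorem 1

### Part (a)

From now on take $\beta=\pi/4$ and $\alpha=0$. By Lemma 5 and Proposition 2(ii), $L-\lambda$ is invertible for $\lambda\in\mathbb R\setminus\mathbb Z$. By (10), for $g\in\mathcal D$, the function $\langle g,(K-\zeta)^{-1}g\rangle$ stays bounded as $\zeta$ approaches a compact subset of $\mathbb R\setminus\mathbb Z$ from above.

So $K$ is purely absolutely continuous off $\mathbb Z$. By Proposition 2(i), $\mathbb Z$ carries no spectral mass. Hence $K$ is purely absolutely continuous, and so is $U(2\pi,0)$. ∎

### Two preliminary facts

Let $U_0$ and $K_0$ correspond to $V=0$. Then $U_0(t,s)$ is $e^{-i(t-s)p^2}$ followed by a bounded translation.

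We use the endpoint Strichartz estimate in Lorentz form [12, Theorem 10.1]:
$$\|e^{it\Delta}\phi\|_{L^2(\mathbb R;L^{6,2}(\mathbb R^3))}\le C\|\phi\|_{L^2}.$$
Apply it in the variables $\pi_\ell x$. Since $|x|^{-1}\in L^{3,\infty}(\mathbb R^3)$ and Lorentz norms are translation invariant,
$$\int_{\mathbb R}\|r_\ell^{-1}U_0(t,s)\phi\|^2dt\le C\|\phi\|^2. \tag{24}$$
Duhamel's formula then gives
$$\|U(t,s)-U_0(t,s)\|\le C|t-s|^{1/2}. \tag{25}$$

Second, let $\psi(t)=U(t,0)\psi_0$ with $\|\psi_0\|=1$. Let $u_\psi\in\mathcal H$ equal $\psi(t)$ for $0\le t<2\pi$. By (3), for any bounded operator $Q$ on $L^2(X)$,
$$\|Qe^{-i\sigma K}u_\psi\|^2=\int_\sigma^{\sigma+2\pi}\|Q\psi(t)\|^2dt. \tag{26}$$

### Part (b)

Let $Q=T(1+T)^{-1}$. For $g\in\mathcal D$ and $\operatorname{Im}\zeta>0$, (10) gives $T(K-\zeta)^{-1}g=(L-\zeta)^{-1}Tg$. For $\chi\in C_c^\infty(\mathbb R\setminus\mathbb Z)$ we have, uniformly in $0<\epsilon\le1$,
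$$Q(K-\lambda-i\epsilon)^{-1}\chi(K)g=\chi(\lambda)\,Q(K-\lambda-i\epsilon)^{-1}g+O(\langle\lambda\rangle^{-1}).$$
By the proof of (a), this is bounded in $L^2(d\lambda;\mathcal H)$.

By Plancherel's theorem, $Qe^{-i\sigma K}\chi(K)g$ is square integrable over $\sigma>0$. It is uniformly continuous in $\sigma$, so it tends to zero. The vectors $\chi(K)g$ are dense. Hence (26) gives
$$\int_\sigma^{\sigma+2\pi}\|Q\psi(s)\|^2ds\to0\qquad(\sigma\to+\infty). \tag{27}$$

Next, for $\delta\le\tau\le2\delta$ and $\phi\in D(T)\subset L^2(X)$,
$$\|1_{|x|<R}\,e^{-i\tau p^2}\phi\|\le C_{R,\delta}\|T\phi\|. \tag{28}$$
Indeed, for time-independent $\phi\in\mathcal D$, rotate the radial contour in $\int e^{i(x-y)^2/4\tau}\phi(y)\,dy$ by $e^{i\pi/4}$. This replaces $\phi$ by $T\phi$, up to a phase. The kernel becomes a Gaussian in $y$ whose $L^2$ norm is bounded for $|x|<R$. The general case follows from the core property.

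Write $\psi(s)=Q\psi(s)+\phi$, where $\phi=(1+T)^{-1}\psi(s)$ and $T\phi=Q\psi(s)$. For $t-2\delta\le s\le t-\delta$, (25) and (28) give
$$\|1_{|x|<R}\,\psi(t)\|\le C\delta^{1/2}+C_{R,\delta}\|Q\psi(s)\|.$$
Average over $s$, let $t\to\infty$ using (27), and then let $\delta\to0$. ∎

### Part (c)

Write the resolvent of $K_0$ as the Laplace transform of (3). Then (24) and Cauchy–Schwarz give $\|r_\ell^{-1}(K_0\pm iM)^{-1}\|\le CM^{-1/2}$ for $M>0$. Thus every Coulomb term is $K_0$-bounded with relative bound zero.

It follows that $1_{|x|<R}(K+i)^{-1}$ is compact. Indeed, $K_0$ is conjugate to $D_t+p^2$ by bounded translations, and the compact operators $1_{|x|<R}(p^2+n+i)^{-1}$ tend to zero in norm as $|n|\to\infty$. The same holds for each $K_Y$.

We claim that for every cluster space $Y$ and all $R,\delta>0$ there is a $C$ such that
$$\|1_{|x_Y|<R}\,u\|\le\delta\|u\|+C\|(K-\lambda)u\|\qquad(\lambda\in\mathbb R,\ u\in D(K)). \tag{29}$$

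First work on $Y$. There are $R'$ and $C$ such that, for all real $\lambda$,
$$\|1_{|x_Y|<R}\,u\|\le\delta\|(K_Y-\lambda+i)u\|+C\|(K_Y-\lambda+i)^{-1}1_{|x_Y|<R'}(K_Y-\lambda)u\|. \tag{30}$$
Otherwise take counterexamples $u_n,\lambda_n$ for $R'=C=n$, normalized by $\|(K_Y-\lambda_n+i)u_n\|=1$. By periodicity we may assume $\lambda_n\to\lambda$. By compactness, a subsequence of $u_n$ has a nonzero weak limit. This limit solves $(K_Y-\lambda)u=0$, contradicting Proposition 2(i).

After a Fourier transform along $Y^\perp$ and conjugation by $e^{ia(t)\cdot\xi}$, the operator $K-I_Y$ has fibres $K_Y+\xi^2$. So (30) also holds on $X$, with $K-I_Y$ in place of $K_Y$.

The first term on its right side is then at most $C_0\delta(\|u\|+\|(K-\lambda)u\|)$, with $C_0$ independent of $\delta$. The operators $(K-I_Y-\lambda+i)^{-1}r_\ell^{-1}$ are bounded uniformly in $\lambda$. So, for any $R''$, the second term is at most
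$$C\|(K-\lambda)u\|+C\sum_{\operatorname{Ran}\pi_\ell\not\subset Y}\Big(\|1_{|x_Y|<R'}1_{r_\ell<R''}\,u\|+\|u\|/R''\Big).$$
Choose $R''$ large, and apply (29) to the larger cluster spaces $Y+\operatorname{Ran}\pi_\ell$. This proves (29) by downward induction on $Y$.

Finally, take $\chi\in C_c^\infty(\mathbb R)$ with $\chi=1$ on $[0,1]$. Apply (29) to $\int e^{i\lambda\sigma}\chi(\sigma/S)e^{-i\sigma K}u_\psi\,d\sigma$, and use Plancherel's theorem in $\lambda$. We obtain
$$\Big(\frac1S\int_0^S\|1_{|x_Y|<R}\,e^{-i\sigma K}u_\psi\|^2d\sigma\Big)^{1/2}\le\big(\delta\|\chi\|+CS^{-1}\|\chi'\|\big)\|u_\psi\|.$$
Let $S\to\infty$ and then $\delta\to0$. With $Y=\operatorname{Ran}\pi_\ell$ and (26), this is (c). ∎
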